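# A short proof that Graph Pricing is hard to approximate beyond 1/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lee proved that, under the Unique Games Conjecture, Graph Pricing is NP-hard to approximate within $1/4+\varepsilon$. We give a short, elementary proof by one direct reduction. Its only analytic tool is Bessel's inequality. The reduction works for arbitrary Label Cover instances, so it also gives NP-hardness without passing through Unique Games.

## 1. Introduction

An instance of **Graph Pricing** is a multigraph whose vertices are *items* and whose edges are *customers*. Customer $c$ has a budget $B_c>0$ and a weight $\mu_c>0$. The goal is to choose prices $p(z)\ge 0$ maximizing

$$
\operatorname{Rev}(p)=\sum_{c=\{z,z'\}}\mu_c\,\bigl(p(z)+p(z')\bigr)\,\mathbf 1\bigl[p(z)+p(z')\le B_c\bigr].
$$

This is the definition used in [Lee15]. We write $\operatorname{opt}$ for the maximum revenue.

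**Theorem 1.** *For every $\varepsilon>0$, it is NP-hard to approximate Graph Pricing within a factor $1/4+\varepsilon$.*

### Previous results

Guruswami et al. [GHK+05] introduced the problem and proved it APX-hard. Balcan and Blum [BB07] gave a $1/4$-approximation algorithm. Assuming Khot's Unique Games Conjecture (UGC) [Kho02], Khandekar, Kimbrel, Makarychev and Sviridenko [KKMS09] proved hardness $1/2+\varepsilon$. Under the same assumption, Lee [Lee15] proved the tight bound $1/4+\varepsilon$.

A proof of the UGC was recently announced [Ope26]. Combined with Lee's theorem, it yields the statement of Theorem 1. We do not use it.

Lee's is the only earlier proof of the tight bound that I know. It reduces Unique Games to an auxiliary problem, Generalized Max-Dicut, and then to Graph Pricing. The analysis uses Mossel's Gaussian bound for correlated spaces, which rests on the invariance principle. It also uses estimates of bivariate Gaussian probabilities and decoding by low-degree influences.

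### What is new

The contribution is the proof, which needs none of those tools and no auxiliary problem. It also does not need the constraints of the starting game to be bijections.

A **Label Cover** instance $G$ consists of disjoint sets $U,V$, a nonempty multiset $E$ of edges in $U\times V$, a finite alphabet $\Sigma$, and a map $\pi_e:\Sigma\to\Sigma$ for each edge. A labeling $\sigma:U\cup V\to\Sigma$ satisfies $e=(u,v)$ if $\pi_e(\sigma(v))=\sigma(u)$. The largest fraction of edges satisfied by a labeling is $\operatorname{val}(G)$. A *unique game* is an instance in which every $\pi_e$ is a bijection.

We prove the following from scratch.

**Theorem 2.** *Fix an integer $q\ge2$ and an alphabet $\Sigma$. There is a deterministic polynomial-time map from Label Cover instances $G$ over $\Sigma$ to Graph Pricing instances such that:*

* *(a) if $\operatorname{val}(G)\ge1-\eta$, then $\operatorname{opt}\ge(1-1/q)(1-q^2\eta)$;*
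* *(b) if $\operatorname{val}(G)\le q^{-4}$, then $\operatorname{opt}\le 1/4+9/q$.*

Given $\varepsilon>0$, choose $q$ so that

$$(1/4+\varepsilon)(1-1/q)(1-1/q^2)>1/4+9/q.$$

A $(1/4+\varepsilon)$-approximation algorithm then distinguishes $\operatorname{val}(G)\ge1-q^{-4}$ from $\operatorname{val}(G)\le q^{-4}$. The UGC asserts that this is NP-hard for some $\Sigma$. So Lee's theorem follows from Theorem 2 with no outside result.

To obtain Theorem 1, replace the UGC by the standard hardness of Label Cover.

**Fact** (PCP theorem and parallel repetition [AS98, ALM+98, Raz98]). *For every $\eta>0$ there is an alphabet $\Sigma$ for which it is NP-hard to distinguish $\operatorname{val}(G)=1$ from $\operatorname{val}(G)\le\eta$.*

### The idea, and what is borrowed

Lee fixes the number of price levels per item before choosing the alphabet of the game. Labels must then be recovered from a dictatorship test with two correlated queries.

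We instead use **one price level for each label**. Each customer wants a "head" item and a "tail" item, and the price of the head names a label outright. The tail is indexed by an independent random string in which just one coordinate, the projection of that label, is reset to zero. By Bessel's inequality, only a few coordinates can matter, however large the alphabet is.

The other ingredients are known:

* Geometrically spaced budgets with reciprocal weights, and the separate accounting for heads and tails, come from [KKMS09, Lee15].
* Acyclic digraphs whose directed cuts contain at most about a quarter of the arcs are due to Alon et al. [ABG+07]. Such graphs were applied to pricing in [KKMS09, Lee15].
* The layered form of Label Cover is due to Dinur, Guruswami, Khot and Regev [DGKR05].
* Indexing items by strings is a form of the long code [BGS98].

We prove everything we need about them.

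## 2. Three small lemmas

Write $[n]=\{1,\dots,n\}$, and set

$$k=q^2,\qquad N=q^3,\qquad L=N+k,\qquad A=\Sigma^L,\qquad \Omega=\{0,\dots,q-1\}^A .$$

### A random pair of layers

Choose $s\in[N]$ uniformly. Independently, choose $(\alpha,\beta)$ uniformly among the pairs with $1\le\alpha<\beta\le k$. Put $i=s+\alpha$ and $j=s+\beta$.

**Lemma 3.** *For all $m_1,\dots,m_L\in[0,1]$, we have $\mathbb E[m_i(1-m_j)]\le 1/4+1/q$.*

*Proof.* Write

$$m_i(1-m_j)=\tfrac12\bigl[m_i(1-m_j)+m_j(1-m_i)\bigr]+\tfrac12(m_i-m_j).$$

For fixed $s$, let $M=m_{s+1}+\dots+m_{s+k}$. The average of the first term over $(\alpha,\beta)$ is at most

$$\frac{M(k-M)}{k(k-1)}\le\frac{k}{4(k-1)}\le\frac14+\frac1{2q}.$$

For fixed $(\alpha,\beta)$, the second term telescopes when summed over $s$. Its average is therefore at most $(\beta-\alpha)/(2N)\le 1/(2q)$. ∎

### Resetting one coordinate

For $x\in\Omega$ and $b\in A$, let $x^b$ be $x$ with coordinate $b$ reset to $0$. Below, $x$ is uniform in $\Omega$.

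**Lemma 4.**

* *(i) For every $g:\Omega\to[0,\infty)$ and $b\in A$, we have $\mathbb E\,g(x^b)\le q\,\mathbb E\,g(x)$.*
* *(ii) For every $g:\Omega\to[0,1]$, at most $q^3$ elements $b\in A$ satisfy $\mathbb E\,g(x^b)>\mathbb E\,g(x)+1/q$.*

*Proof.* We have $\mathbb E\,g(x^b)=\mathbb E\bigl[g(x)\cdot q\mathbf 1[x_b=0]\bigr]$, which gives (i).

The functions $\chi_b(x)=q\mathbf 1[x_b=0]-1$ are independent with mean zero, so they are orthogonal. Also $\mathbb E\chi_b^2=q-1$. Bessel's inequality gives

$$\sum_b\bigl(\mathbb E\,g(x^b)-\mathbb E\,g(x)\bigr)^2=\sum_b\bigl(\mathbb E[g\chi_b]\bigr)^2\le(q-1)\,\mathbb E[g^2]\le q.$$

So at most $q^3$ of the summands exceed $1/q^2$. ∎

### Layering the game

For $i\in[L]$, *layer $i$* is the set $W_i=V^i\times U^{L-i}$. A tuple of edges $\mathbf e=(e_1,\dots,e_L)$, with $e_t=(u_t,v_t)$, determines one point in each layer:

$$w_i=(v_1,\dots,v_i,u_{i+1},\dots,u_L)\in W_i .$$

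For $i<j$ it also determines a map $\pi=\pi_{\mathbf e,i,j}:A\to A$. This map applies $\pi_{e_t}$ in each coordinate $t$ with $i<t\le j$, and leaves the other coordinates unchanged.

**Lemma 5.** *Fix $i<j$ and a map $\lambda:W_j\to A$. For each $w\in W_i$, fix a list $S(w)\subseteq A$ of size at most $K$. Then, for uniform $\mathbf e\in E^L$,*

$$\Pr\bigl[\pi(\lambda(w_j))\in S(w_i)\bigr]\le K\operatorname{val}(G).$$

*Proof.* By padding the lists and taking a union bound over positions, it suffices to treat singleton lists $S(w)=\{\lambda'(w)\}$.

Fix all edges except $e_j$. Then $w_j$ depends only on $v_j$, and $w_i$ depends only on $u_j$. Thus the $j$-th coordinates of $\lambda(w_j)$ and $\lambda'(w_i)$ define a labeling of $V$ and $U$. If $\pi(\lambda(w_j))=\lambda'(w_i)$, this labeling satisfies the uniformly random edge $e_j$. That has probability at most $\operatorname{val}(G)$. ∎

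## 3. Proof of Theorem 2

### The construction

**Items.** There is an item $(w,x)$ for every $w\in W_1\cup\dots\cup W_L$ and $x\in\Omega$. Its layer is the layer of $w$.

**Price levels.** Identify $A$ with $[R]$, where $R=|\Sigma|^L$. For $j\in[L]$ and $a\in A$, put

$$\tau_j=q^{(L-j)R},\qquad B(j,a)=\tau_j\,q^{a}.$$

The numbers $B(j,a)$ are distinct powers of $q$, and

$$B(j,a)\le\tau_i\quad\text{whenever } i<j. \tag{1}$$

**Customers.** Choose $s,\alpha,\beta$, and hence $i<j$, as in Lemma 3. Choose $\mathbf e\in E^L$ and $x,y\in\Omega$ uniformly, with all choices independent. For each outcome $\omega=(s,\alpha,\beta,\mathbf e,x,y)$ and **each** $a\in A$, create a customer who wants the two items

$$T_a=\bigl(w_i,\;x^{\pi(a)}\bigr)\quad\text{(the tail)},\qquad H=(w_j,\;y)\quad\text{(the head)}.$$

Her budget is $B(j,a)$ and her weight is $\Pr[\omega]/B(j,a)$. Thus

$$
\operatorname{Rev}(p)=\mathbb E_\omega\sum_{a\in A}\frac{p(T_a)+p(H)}{B(j,a)}\;\mathbf 1\bigl[p(T_a)+p(H)\le B(j,a)\bigr]. \tag{2}
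$$

Since $q$, $L$ and $R$ are constants, the construction takes polynomial time.

### Completeness

Let $\sigma$ satisfy at least a $1-\eta$ fraction of $E$. Applying $\sigma$ coordinatewise gives a label $\sigma(w)\in A$ to each point $w$ of each layer. For $w\in W_i$, set

$$
p(w,x)=\begin{cases}0&\text{if }x_{\sigma(w)}=0,\\ B(i,\sigma(w))&\text{otherwise.}\end{cases} \tag{3}
$$

In (2), keep only the term $a=\sigma(w_j)$. With probability at least $1-k\eta$, the labeling satisfies all of $e_{i+1},\dots,e_j$. In that case $\pi(a)=\sigma(w_i)$, so $p(T_a)=0$.

Whatever the other choices are, $p(H)=B(j,a)$ with probability $1-1/q$ over $y$. When both events occur, the term equals $1$. This proves (a).

### Soundness

Assume $\operatorname{val}(G)\le q^{-4}$, and let $p$ be any pricing. Call an item $z$ of layer $i$ *cheap* if $p(z)\le\tau_i$. Let $f$ be the indicator function of the cheap items, and let $\varphi(r)=r\,\mathbf 1[r\le1]$ for $r\ge0$.

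A customer who buys can afford each of her two items, and by (1) her tail is cheap. So (2) gives

$$
\operatorname{Rev}(p)\le
\underbrace{\mathbb E\sum_a\varphi\!\left(\frac{p(T_a)}{B(j,a)}\right)}_{\text{Tails}}
+\underbrace{\mathbb E\sum_a\varphi\!\left(\frac{p(H)}{B(j,a)}\right)f(T_a)}_{\text{Heads}} .
$$

We use one fact about geometric series.

> $(*)$ Fix $r\ge0$, and let $B$ range over distinct powers of $q$. The largest of the numbers $\varphi(r/B)$ is at most $1$. The others sum to at most $q^{-1}+q^{-2}+\dots\le2/q$. In particular, the total is at most $2$.

**Step 1: tails earn little.** By Lemma 4(i),

$$\text{Tails}\le q\;\mathbb E\sum_a\varphi\!\left(\frac{p(w_i,x)}{B(j,a)}\right).$$

Fix $s,\mathbf e,x$. For each of the $k-1$ values of $\alpha$, the price $p(w_{s+\alpha},x)$ is fixed, while the budgets $B(s+\beta,a)$ are distinct as $(\beta,a)$ varies. By $(*)$, the sum over all $(\beta,a)$ is at most $2$. Therefore

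$$\text{Tails}\le q\cdot\frac{2(k-1)}{\binom k2}=\frac4q. \tag{4}$$

**Step 2: the price of a head names a label.** For each item $z$, say in layer $j$, fix a label $\ell(z)\in A$ that maximizes $\varphi(p(z)/B(j,a))$ over $a$. We claim that

$$\sum_a\varphi\!\left(\frac{p(H)}{B(j,a)}\right)f(T_a)\le\frac2q+\bigl(1-f(H)\bigr)\,f\bigl(T_{\ell(H)}\bigr). \tag{5}$$

If $H$ is not cheap, this follows from $(*)$. If $H$ is cheap, then $p(H)/B(j,a)\le q^{-a}$ for every $a\in[R]$, so the whole sum is at most $2/q$.

**Step 3: that label rarely helps.** For each point $w$ of each layer, define

$$m(w)=\mathbb E_x f(w,x),\qquad S(w)=\bigl\{b\in A:\ \mathbb E_x f(w,x^b)>m(w)+1/q\bigr\}.$$

By Lemma 4(ii), $|S(w)|\le q^3$. Neither $H$ nor $\pi$ depends on $x$. Averaging over $x$ alone therefore gives

$$\mathbb E_x\,f\bigl(T_{\ell(H)}\bigr)\le m(w_i)+\frac1q+\mathbf 1\bigl[\pi(\ell(H))\in S(w_i)\bigr].$$

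For fixed $i,j,y$, apply Lemma 5 with $\lambda(w)=\ell(w,y)$. It shows that the indicator has expectation at most $q^3\operatorname{val}(G)\le1/q$. Substituting into (5), and then averaging over $y$, we get

$$\text{Heads}\le\frac4q+\mathbb E\bigl[m(w_i)\,(1-f(w_j,y))\bigr]=\frac4q+\mathbb E\bigl[m(w_i)\,(1-m(w_j))\bigr].$$

The pair $(i,j)$ is independent of $\mathbf e$. So for each fixed $\mathbf e$, Lemma 3 applies to the numbers $m(w_1),\dots,m(w_L)$. Hence $\text{Heads}\le1/4+5/q$.

Adding (4) gives $\operatorname{Rev}(p)\le1/4+9/q$. This proves (b), and with it Theorems 2 and 1. ∎

## 4. Two by-products

Nothing above depends on this section.

**Unit weights and bounded budgets.** All outcomes $\omega$ are equally likely, and every budget is an integer dividing $q^{LR}$. Rescale the weights to the integers $q^{LR}/B(j,a)$, and replace each customer by that many copies. This shows that Theorem 1 holds for unit-weight customers whose budgets are integers bounded by a constant depending only on $\varepsilon$.

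**Sherali–Adams gaps.** An $r$-round Sherali–Adams solution assigns to each set of at most $r$ variables a distribution on their values, with consistent marginals. Its value is obtained by evaluating each term of the objective under these distributions.

Our reduction also recovers Lee's integrality gap for Graph Pricing from the following theorem of Charikar, Makarychev and Makarychev [CMM09].

> For every $\eta>0$ there are $\Sigma$ and $\kappa>0$ such that, for infinitely many $n$, some unique game over $\Sigma$ on an $n$-vertex graph (not necessarily bipartite) has value at most $\eta$ and an $n^\kappa$-round solution of value at least $1-\eta$.

**Corollary 6** (first proved in [Lee15]). *For every $\varepsilon>0$ there is $\delta>0$ such that, for infinitely many $n'$, some Graph Pricing instance with $n'$ items has optimum at most $1/4+\varepsilon$ times its $(n')^\delta$-round Sherali–Adams value.*

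*Proof.* Choose $q$ as in Section 1. Take the game above with $\eta=q^{-4}/4$, and let $G$ be its bipartite double cover.

Given a labeling of $G$, let each original vertex take the label of one of its two copies at random. Each satisfied edge of $G$ has both its ends selected with probability $1/4$. Hence $\operatorname{val}(G)\le4\eta=q^{-4}$, and Theorem 2 gives $\operatorname{opt}\le1/4+9/q$.

For the fractional solution, give both copies of each vertex the same label, and price the items by (3). Each price depends on the labels of at most $L$ original vertices. The local distributions on labels thus induce an $\lfloor n^\kappa/L\rfloor$-round solution for pricing.

To bound its value, run the completeness argument with $\sigma$ drawn from the local distribution on the at most $2L$ endpoints of $\mathbf e$. By consistency, each $e_t$ is violated with overall probability at most $\eta$. The value is therefore at least $(1-1/q)(1-k\eta)\ge(1-1/q)(1-1/q^2)$.

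There are $n'=\Theta(n^L)$ items, so $\delta=\kappa/(2L)$ works for large $n$. ∎

Lee also proves quantitative bounds for Generalized Max-Dicut with a prescribed number of labels. Our proof bypasses that problem, and we do not reprove those bounds.
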